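\documentclass[a4paper, 10pt, oneside, reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\hypersetup{colorlinks = true, linkcolor = {blue}, citecolor = {blue}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rque}[thm]{Remark}

\def \F {\mathbb{F}}
\def \Z {\mathbb{Z}}
\def \A {\mathbb{A}}
\def \PP {\mathbb{P}}
\def \Gm {\mathbb{G}_m}
\def \Qlb {\overline{\mathbb{Q}}_{\ell}}
\def \Lpsi {\mathcal{L}_{\psi}}
\def \Lchi {\mathcal{L}_{\chi}}
\def \cC {\mathcal{C}}
\def \cG {\mathcal{G}}
\def \cH {\mathcal{H}}
\def \cK {\mathcal{K}}
\def \cL {\mathcal{L}}
\def \cM {\mathcal{M}}
\def \cQ {\mathcal{Q}}
\def \cR {\mathcal{R}}
\def \cT {\mathcal{T}}
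\def \gs {\mathfrak{g}}
\def \Sz {\mathrm{Sz}}
\def \Ree {\mathrm{Ree}}
\def \Aut {\mathrm{Aut}}
\def \Gal {\mathrm{Gal}}
\def \Frob {\mathrm{Frob}}
\def \FT {\mathrm{FT}}
\def \Tr {\mathrm{Tr}}
\def \id {\mathrm{id}}
\def \pr {\mathrm{pr}}
\def \RGamma {\mathrm{R}\Gamma}

\title[Katz's local systems for the Suzuki and Ree groups]{Deligne-Lusztig kernels and Katz's local systems for the Suzuki and Ree groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent\textbf{Abstract.} Let $q \geq 8$ be an odd power of $2$. Katz defined a local system on the affine line by an exponential sum in Witt vectors, and conjectured that its geometric monodromy group is the Suzuki group $\Sz(q)$. We prove this conjecture and compute the arithmetic monodromy group. The method is to pull a kernel back along twisted graphs of Frobenius and to average it against an Artin-Schreier sheaf. We then prove the corresponding theorem for the small Ree groups.

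\bigskip

\tableofcontents

\section{Introduction}

Let $G$ be an adjoint simple group in characteristic $p$ and $F$ a Steinberg endomorphism such that $G^F$ has rank one. The Deligne-Lusztig variety of a simple reflection \cite{DL} is then a curve, whose compactification is a $G^F$-covering of the projective line branched over two points. Gross \cite{Gross} observed that small representations of $G^F$ give in this way rigid local systems with finite monodromy. One expects such local systems to be computed by simple exponential sums. Katz found these sums for the linear and unitary groups \cite{KatzA1}, and made conjectures for the two remaining families, the Suzuki groups and the small Ree groups \cite{KatzERS}.

In the Suzuki case the sum is the following. Let $n \geq 1$ and put
\begin{equation*}
q_0 = 2^n, \qquad q = 2q_0^2, \qquad m = q - 2q_0 + 1, \qquad D = q_0(q-1).
\end{equation*}
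Let $\psi_2$ be the character of $W_2(\F_2) = \Z/4$ with $\psi_2(1) = i$. There is a local system $\cK_q$ of rank $D$ on $\A^1_{\F_2}$ whose trace at a point $t$ of a finite field $k$ is
\begin{equation*}
- \sum_{x \in k} \psi_2 \Big( \Tr_{W_2(k)/W_2(\F_2)} \Big[ x^m, \ tx + \sum_{j=1}^{n} x^{m(1+2^j)} \Big] \Big).
\end{equation*}
Katz conjectured that its geometric monodromy group is $\Sz(q)$. Alp\"oge, Katz, Navarro, O'Brien and Tiep \cite{AKNOT} showed that this group is either $\Sz(q)$ or $\mathrm{SL}_D$, and settled the case $q = 8$. To our knowledge the conjecture was open for every larger $q$.

\begin{thm}[Theorem \ref{thmSuzuki}]\label{thmSuzukiIntro}
For all $n \geq 1$, the geometric monodromy group of $\cK_q$ is $\Sz(q)$, in one of its two irreducible representations of degree $D$. For $\gamma = (-i)^n(i-1)$, the arithmetic monodromy group of $\cK_q \otimes \gamma^{-\deg}$ is $\Aut(\Sz(q))$ over $\F_2$ and $\Sz(q)$ over $\F_q$.
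\end{thm}

The constant $1 - (-1)^n i$ used in \cite{AKNOT} equals $\gamma$ if $n \equiv 1,2 \pmod 4$, and $-\gamma$ otherwise. In the second case, twisting by it gives the group $\{\pm 1\} \times \Aut(\Sz(q))$ over $\F_2$.

The method has a parallel in Eteve's work \cite{Eteve} on the sheaves of Kazhdan and Laumon \cite{KL}. He obtains the cohomology of a Deligne-Lusztig variety by pulling a kernel back along the graph of Frobenius. In doing so he regards the variety as a level set of a function on a larger space, and replaces it by the Artin-Schreier sheaf of that function. To compute Whittaker coefficients he averages the kernel against $\Lpsi$ \emph{before} taking cohomology. The integrand is then linear in one variable, and the average collapses onto a small subvariety.

In our setting the graph of $F$ is replaced by the graph of $g_tF$, where $g_t$ runs through a coset of a root subgroup of $\mathrm{Sp}_4$. The result is a local system on the $t$-line whose monodromy is finite by Lang's theorem, and averaging the kernel computes its Fourier transform. The twisted Deligne-Lusztig curves turn out to be, up to three points and a radicial map, the level sets of
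\begin{equation}\label{eqP}
P(v,A) = A + v^q + vA^{2q_0} + v^{2q_0}A^q .
\end{equation}
Every term of $P$ is additive in $v$ or independent of it. The average therefore collapses onto a double covering of the line, on which Katz's Witt vector appears.

\begin{thm}[Theorem \ref{thmComparison}]
The sum of $\cK_q$ and its complex conjugate is isomorphic, over $\F_2$, to the $H^1$ of a family of twists of the Deligne-Lusztig curve of $\Sz(q)$.
\end{thm}

For the Ree groups the average has to be evaluated locally, near $t = \infty$, and rigidity then gives the global answer. Let now $q_0 = 3^n$ with $n \geq 1$, $q = 3q_0^2$ and $m = q - 3q_0 + 1$. Let $\chi$ be the quadratic character, $\gs = \psi(1) - \psi(-1)$ the Gauss sum of $\F_3$, and
\begin{equation}\label{eqf}
f(y) = y^{q+3q_0+1} - y^{3q_0+2} - y^{2q_0+1} - y .
\end{equation}

\begin{thm}[Theorem \ref{thmRee}]\label{thmReeIntro}
Let $\cK'_q$ be the local system on $\A^1_{\F_3}$ whose trace at $t \in k$ is
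\begin{equation*}
-\sum_{x \in k^{\times}} \chi(x)\psi\big(f(x^m) + tx\big).
\end{equation*}
Its geometric monodromy group is $\Ree(q) = {}^2G_2(q)$, in its irreducible representation of degree $q^2-q+1$. The arithmetic monodromy group of $\cK'_q \otimes \gs^{-\deg}$ is $\Aut(\Ree(q))$ over $\F_3$ and $\Ree(q)$ over $\F_q$.
\end{thm}

This gives the explicit formula for Gross's local system that is sought in the Ree part of \cite{KatzERS}. We derive $f$ from the curve, and have not compared our normalization with the one in that paper.

\subsection*{Organization.}

Section \ref{secKernels} treats kernels along twisted graphs and recalls the Fourier transform. Theorem \ref{thmSuzukiIntro} is proved in section \ref{secSuzuki} and theorem \ref{thmReeIntro} in section \ref{secRee}.

\subsection*{Acknowledgments.}

We use the kernel language of \cite{Eteve} but none of its theorems; the underlying trace formalism is developed in \cite{EteveJordan} and \cite{GRV}. Restricting the Lang covering to a line in order to obtain coverings of $\A^1$ goes back to Nori \cite{Nori}, and our line is a twisted form of Steinberg's cross-section. The model of the Suzuki curve in $\PP^3$ comes from the polarity of Tits \cite{Tits}, see \cite{ED}. Lemma \ref{lemPhase} is a stationary phase argument in the spirit of \cite{AS}, and lemma \ref{lemDet} is the Hasse-Davenport argument as used in \cite{KatzG2}.

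\subsection*{Conventions.}

We fix an algebraic closure $\F$ of $\F_p$, a prime $\ell \neq p$ and an isomorphism $\Qlb \simeq \mathbb{C}$. Schemes are defined over $\F_p$ unless we say otherwise, and cohomology groups are geometric. The functors $f_!$ and $f_*$ are derived. The geometric Frobenius of $\F_q$ is $\Frob_q$, and $\gamma^{\deg}$ is the geometrically constant sheaf on which $\Frob_p$ acts by $\gamma$. We fix a nontrivial character $\psi$ of $\F_p$. Characters are extended to finite fields by the trace or the norm. For two functions $a,b$ we write $a \sim b$ if $a - b = c^p - c$ for some function $c$. We use three standard rules.
\begin{enumerate}
\item[(A1)] If $a \sim b$ then $\Lpsi(a) \simeq \Lpsi(b)$.
\item[(A2)] Let $c$ be a function on $S$ and $v$ the coordinate on $\A^1$. For $\pr : S \times \A^1 \rightarrow S$, the complex $\pr_!\Lpsi(cv)$ is $\Qlb(-1)[-2]$ on $\{c = 0\}$, extended by zero.
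\item[(A3)] A universal homeomorphism changes neither sheaves nor their direct images.
\end{enumerate}

\section{Kernels and twisted graphs of Frobenius}\label{secKernels}

\subsection*{The trace of a kernel in families.}

Let $G$ be a connected reductive group with a Steinberg endomorphism $F$ defined over $\F_p$. Let $X$ and $X'$ be $G$-varieties and $\pi : X \rightarrow X'$ a morphism with $\pi(gz) = F(g)\pi(z)$. A kernel is a sheaf $K$ on $X \times X'$ which is equivariant for the diagonal action of $G$. The group $G^F \rtimes \Gal(\F/\F_p)$ acts on the cohomology of $(\id \times \pi)^*K$.

\begin{defi}
Let $\delta : G \times X \rightarrow X \times X'$ be the map $(g,z) \mapsto (g^{-1}z, \pi(z))$. We set $\cT(K) = \pr_{G,!}\,\delta^*K$. This is a complex on $G$ with stalk $\RGamma_c(X, (\id \times \pi)^*K)$ at $1$.
\end{defi}

The Lang map $L(h) = hF(h)^{-1}$ defines a Galois covering $G_{\F} \rightarrow G$ with group $G^F \rtimes \Gal(\F/\F_p)$.

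\begin{lem}\label{lemLang}
The sheaf $\cH^j(\cT(K))$ is the local system attached to this covering and to the representation $H^j_c(X, (\id \times \pi)^*K)$.
\end{lem}

\begin{proof}
We pull back along $L$ and substitute $z = hz'$. We have $\delta(L(h), hz') = (F(h)z', F(h)\pi(z'))$. As $K$ is equivariant, $L^*\cT(K)$ is therefore the constant complex $\RGamma_c(X, (\id \times \pi)^*K)$. The substitution is defined over $\F_p$, and it turns the translation $h \mapsto hs$ by $s \in G^F$ into $z' \mapsto s^{-1}z'$. This identifies the descent datum.
\end{proof}

\subsection*{Recollection on the Fourier transform.}

For a complex $M$ on $\A^1$ we set $\FT_{\psi}(M) = \pr_{2,!}(\pr_1^*M \otimes \Lpsi(xt))[1]$. This is an autoequivalence of the category of perverse sheaves, and $\FT_{\psi^{-1}}\FT_{\psi}(M) = M(-1)$. It exchanges geometrically constant complexes and complexes supported at $0$.

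Let $\mathcal{A}$ be an irreducible middle extension sheaf on $\A^1_{\F}$, lisse on $\Gm$, tame at $0$ and not of the form $\Lpsi(cx)$. Then $\FT_{\psi}(\mathcal{A}[1]) = \mathcal{A}'[1]$ for an irreducible middle extension $\mathcal{A}'$. We write $\mathcal{A}_{\infty}$ for the local monodromy at infinity and $\mathcal{A}_{\infty}^{>1}$ for its part of slopes $>1$. The following facts are due to Laumon, see \cite[2.3, 2.4]{Laumon} and \cite[7.3--7.5]{KatzESDE}.
\begin{enumerate}
\item[(F1)] There is an autoequivalence $\Phi_{\psi}$ of the category of representations of inertia with all slopes $>1$, with inverse $\Phi_{\psi^{-1}}$. It sends an object of rank $r$ and Swan conductor $s$ to one of rank $s-r$.
\item[(F2)] The representation $\mathcal{A}'_{\infty}$ is the direct sum of $\Phi_{\psi}(\mathcal{A}_{\infty}^{>1})$ and of a tame representation, whose rank is the drop of $\mathcal{A}$ at $0$.
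\item[(F3)] If all slopes of $\mathcal{A}_{\infty}$ are $>1$, then $\mathcal{A}'$ is lisse on $\A^1$. If each slope is $0$ or $>1$, then $\mathcal{A}'$ is lisse on $\Gm$ and tame at $0$.
\end{enumerate}

\begin{rque}\label{rqueAverage}
Let $t \mapsto g_t$ be a morphism $\A^1 \rightarrow G$. By base change and the projection formula, the Fourier transform of the pullback of $\cT(K)$ is, up to a shift, the integral of $K(g_t^{-1}z, \pi(z)) \otimes \Lpsi(xt)$ over $t$ and $z$. If $g_t$ is a coset of a root subgroup, this amounts to averaging a translate of $K$ against $\Lpsi(xt)$ on the first factor and then restricting to the graph of $\pi$, as in \cite[Section 4]{Eteve}.
\end{rque}

\section{The Suzuki groups}\label{secSuzuki}

In this section $p = 2$, the integers $q_0, q, m, D$ are those of theorem \ref{thmSuzukiIntro}, and $\theta = 2q_0$. Note that $q_0\theta = q$ and $m(q_0+1) = D+1$.

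\subsection*{Katz's local system.}

Witt vectors of length two are added by the rule $[a,b] + [a',b'] = [a+a', b+b'+aa']$. A Witt vector of functions defines a rank one sheaf $\cL_{\psi_2}([a,b])$, additively in the vector. This sheaf is trivial for vectors of the form $[a^2,b^2] - [a,b]$, and $\cL_{\psi_2}([0,b]) = \Lpsi(b)$. We set
\begin{equation*}
b(y) = \sum_{j=1}^n y^{1+2^j}, \qquad \cQ(y) = \cL_{\psi_2}([y, b(y)]).
\end{equation*}
The sheaves $\cK_q$ and $\overline{\cK}_q$ are defined by
\begin{equation*}
\cK_q[1] = \FT_{\psi}(\cQ(x^m)[1]), \qquad \overline{\cK}_q[1] = \FT_{\psi}(\cQ(x^m)^{-1}[1]).
\end{equation*}
At infinity, $\cL_{\psi_2}([y,0])$ has Swan conductor $2$ and $\Lpsi(b(y))$ has Swan conductor $q_0+1 > 2$. As $m$ is odd, $\cQ(x^m)$ has Swan conductor $D+1$. By (F1)--(F3), both $\cK_q$ and $\overline{\cK}_q$ are lisse on $\A^1$ and geometrically irreducible of rank $D$.

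\subsection*{The Suzuki curve.}

Let $G = \mathrm{Sp}_4$, for the form $z_0z_3' + z_3z_0' + z_1z_2' + z_2z_1'$. Let $X = \PP^3$ and let $X'$ be the variety of isotropic lines. The Pl\"ucker coordinates of such a line satisfy $l_{03} = l_{12}$ and $l_{01}l_{23} + l_{02}l_{13} = l_{03}^2$, so the line is determined by $(l_{01}, l_{02}, l_{13}, l_{23})$. The action of $G$ on these four coordinates is the special isogeny $\sigma : G \rightarrow G$, whose square is the Frobenius endomorphism of $G$ over $\F_2$. For $F = \sigma^{2n+1}$ we have $G^F = \Sz(q)$. We define $\pi : X \rightarrow X'$ by
\begin{equation*}
(l_{01}, l_{02}, l_{13}, l_{23}) = (z_0^{\theta}, z_1^{\theta}, z_2^{\theta}, z_3^{\theta}), \qquad l_{03} = l_{12} = (z_0z_3 + z_1z_2)^{q_0}.
\end{equation*}
Since $\sigma F$ raises matrix entries to the power $\theta$, we have $\pi(gz) = F(g)\pi(z)$.

Our kernel $K$ is the constant sheaf on the incidence variety in $X \times X'$. Then $(\id \times \pi)^*K$ is the constant sheaf on $C = \{z : z \in \pi(z)\}$. The image under $F$ of a flag $(z,l)$ is a flag with line $\pi(z)$. Hence $z \mapsto (z, \pi(z))$ identifies $C$ with the variety of flags having the same line as their image under $F$. This is the compactified Deligne-Lusztig curve. We use the following facts; the first is in \cite{Lusztig} and \cite{HS}, the others are in \cite{Suzuki}.
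\begin{enumerate}
\item[(S1)] The curve $C$ is smooth, projective and geometrically connected. We have $H^1(C) = \rho \oplus \bar{\rho}$, where $\rho$ and $\bar{\rho}$ are the two irreducible representations of $\Sz(q)$ of degree $D$. On each summand $\Frob_q$ acts by one of the scalars $q_0(-1 \pm i)$.
\item[(S2)] The character values of $\rho$ and $\bar{\rho}$ lie in $\{D, -q_0, \pm iq_0, 0, \pm 1\}$.
\item[(S3)] The group $\Sz(q)$ is simple, and $\Aut(\Sz(q)) = \Sz(q) \rtimes \Gal(\F_q/\F_2)$. A proper subgroup lies in a Borel subgroup, or has order at most $4(q+\theta+1)$, or is isomorphic to $\Sz(q^{1/e})$ with $e \geq 3$.
\end{enumerate}

\subsection*{A family of twisted curves.}

For $t \in \A^1$ we define $g_t \in G$ by
\begin{equation*}
g_t^{-1}(z_0,z_1,z_2,z_3) = (z_0, \ z_2 + tz_1, \ z_1, \ z_3).
\end{equation*}
Let $\cC = \{(t,z) : g_t^{-1}z \in \pi(z)\}$ and let $\varpi : \cC \rightarrow \A^1$ be the projection. The pullback of $\cT(K)$ to this line is $\varpi_*\Qlb$. We set $\cH = \mathrm{R}^1\varpi_*\Qlb$. By lemma \ref{lemLang}, this local system is given by the action on $H^1(C)$ through a homomorphism
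\begin{equation}\label{eqMonodromy}
\pi_1(\A^1_{\F_2}) \rightarrow \Sz(q) \rtimes \Gal(\F/\F_2)
\end{equation}
compatible with the projections to $\Gal(\F/\F_2)$. By the same lemma, $\mathrm{R}^0\varpi_*\Qlb$ and $\mathrm{R}^2\varpi_*\Qlb$ are geometrically constant.

\begin{thm}\label{thmComparison}
There is an isomorphism $\cH \simeq \cK_q \oplus \overline{\cK}_q$ of sheaves on $\A^1_{\F_2}$.
\end{thm}

We deduce this from three lemmas. Let $\cC^{\circ} \subset \cC$ be the open subset $z_0 \neq 0$, and let $P$ be the polynomial \eqref{eqP}.

\begin{lem}\label{lemPlane}
The complement of $\cC^{\circ}$ is the union of three disjoint sections of $\varpi$. There is a universal homeomorphism $\{(t,v,A) : t^q = P(v,A)\} \rightarrow \cC^{\circ}$ over the $t$-line.
\end{lem}

Let $\wp : \A^1 \rightarrow \A^1$ be the double covering $h \mapsto y = h^2 + h$, and let $\cR = \wp_*\Lpsi(y^{q_0}h)$.

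\begin{lem}\label{lemAverage}
On $\Gm$ we have $\FT_{\psi}(\cH[1]) \simeq \cR(x^m)(-1)[1]$.
\end{lem}

\begin{lem}\label{lemWitt}
We have $\wp^*\cQ \simeq \Lpsi(y^{q_0}h)$ and $\cR \simeq \cQ \oplus \cQ^{-1}$.
\end{lem}

\begin{proof}[Proof of theorem \ref{thmComparison}]
The sheaf $\cH$ has finite geometric monodromy, so the perverse sheaf $M = \FT_{\psi}(\cH[1])$ is geometrically semisimple. By lemma \ref{lemAverage} it is geometrically the sum of $\cR(x^m)[1]$ and of a sheaf supported at $0$. By Fourier inversion and lemma \ref{lemWitt}, $\cH$ is geometrically the sum of $\cK_q \oplus \overline{\cK}_q$ and of a constant sheaf. The constant summand is zero, because $\cH$ has rank $2D$. Thus $M$ is the intermediate extension of its restriction to $\Gm$. The isomorphism of lemma \ref{lemAverage} therefore extends to $\A^1_{\F_2}$, and we apply Fourier inversion over $\F_2$.
\end{proof}

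\subsection*{Proof of lemma \ref{lemPlane}}

We work with points over an algebraically closed field. Write $r = g_t^{-1}z$ and $l = \pi(z)$. The condition $r \in l$ consists of the four equations $r_il_{jk} + r_jl_{ik} + r_kl_{ij} = 0$ for $i<j<k$.

Assume first that $z_0 = 0$, and recall that $r_1 = z_2 + tz_1$. The equations become
\begin{gather*}
r_1z_1^{\theta} = 0, \qquad r_1(z_1z_2)^{q_0} = 0, \qquad z_1(z_1z_2)^{q_0} + z_3z_1^{\theta} = 0, \\
r_1z_3^{\theta} + z_1z_2^{\theta} + z_3(z_1z_2)^{q_0} = 0.
\end{gather*}
If $z_1 = 0$ they reduce to $z_2z_3 = 0$. If $z_1 = 1$ they are equivalent to $z_2 = t$ and $z_3 = t^{q_0}$. This gives the three sections $[0:0:1:0]$, $[0:0:0:1]$ and $[0:1:t:t^{q_0}]$.

Assume now that $z = (1,a,b,c)$. Then $r = (1, r_1, a, c)$ with $r_1 = b + ta$. The line $l$ is spanned by $(1,0,e,b^{\theta})$ and $(0,1,a^{\theta},e)$, where $e = (c+ab)^{q_0}$. So $r \in l$ if and only if
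\begin{equation*}
e = a + r_1a^{\theta} \qquad \text{and} \qquad c = b^{\theta} + r_1e.
\end{equation*}
We use $b = r_1 + ta$ and $c = b^{\theta} + r_1(a + r_1a^{\theta})$ to eliminate $b$ and $c$. This gives $c + ab = r_1^{\theta} + (r_1^2 + t^{\theta})a^{\theta} + ta^2$, and one equation remains:
\begin{equation*}
a + r_1a^{\theta} = \big(r_1^{\theta} + (r_1^2 + t^{\theta})a^{\theta} + ta^2\big)^{q_0}.
\end{equation*}
We substitute $a = A^{q_0}$ and $r_1 = (v+t)^{q_0}$, and take $q_0$-th roots. The equation becomes
\begin{equation*}
A + (v+t)A^{\theta} = v^q + t^q + v^{\theta}A^q + tA^{\theta},
\end{equation*}
that is, $t^q = P(v,A)$. These formulas define a finite morphism to $\cC^{\circ}$ which is bijective on geometric points, hence a universal homeomorphism. \qed

\subsection*{Proof of lemma \ref{lemAverage}}

Let $\varpi^{\circ}$ be the restriction of $\varpi$ to $\cC^{\circ}$. By lemma \ref{lemPlane}, the complex $\varpi^{\circ}_!\Qlb$ differs from $\cH[-1]$ by geometrically constant complexes, whose Fourier transforms vanish on $\Gm$. It is therefore enough to show that on $\Gm$
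\begin{equation}\label{eqGoal}
\FT_{\psi}(\varpi^{\circ}_!\Qlb)[-1] \simeq \cR(x^m)(-1)[-2].
\end{equation}
As in remark \ref{rqueAverage}, the left hand side is the integral of $\Lpsi(xt)$ over $\cC^{\circ}$. We have $xt \sim x^qt^q$, and the surface $t^q = P(v,A)$ maps to the $(v,A)$-plane by a universal homeomorphism. By lemma \ref{lemPlane} and (A3), we must integrate $\Lpsi(x^qP(v,A))$ over this plane. Now
\begin{align*}
x^qP(v,A) &= x^qA + (xv)^q + x^qvA^{\theta} + (x^{q_0}vA^{q_0})^{\theta} \\
&\sim x^qA + v\,\big(x + x^qA^{2q_0} + x^{q_0}A^{q_0}\big).
\end{align*}
By (A1) and (A2), integrating over $v$ leaves the complex $\Lpsi(x^qA)(-1)[-2]$ on the curve
\begin{equation*}
x^qA^{2q_0} + x^{q_0}A^{q_0} = x, \qquad x \neq 0.
\end{equation*}
Put $h = x^{q-q_0}A^{q_0}$. After multiplication by $x^{q-2q_0}$ the equation reads $h^2 + h = x^m$, and $(x,A) \mapsto (x,h)$ is a universal homeomorphism onto the curve with this equation. Finally
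\begin{equation*}
x^qA \sim x^{qq_0}A^{q_0} = x^{qq_0 - q + q_0}h = (x^m)^{q_0}h.
\end{equation*}
This proves \eqref{eqGoal}. \qed

\subsection*{Proof of lemma \ref{lemWitt}}

Let $y = h^2+h$. We have $[h^2,0] - [h,0] = [y, h^2+h^3]$, hence $\wp^*\cQ \simeq \Lpsi(b(y) + h^2 + h^3)$. Put $e_j = h^{1+2^j}$. For $j \geq 1$,
\begin{equation*}
y^{1+2^j} = e_j^2 + e_{j-1}^2 + e_{j+1} + e_j \sim e_{j-1} + e_{j+1}.
\end{equation*}
Summing over $j$ gives $b(y) \sim e_0 + e_1 + e_n + e_{n+1}$. As $e_0 + e_1 = h^2 + h^3$ and $e_n + e_{n+1} = y^{q_0}h$, the first claim follows. The projection formula then gives $\cR \simeq \cQ \oplus (\cQ \otimes \Lpsi(y))$. Since $2[y,b(y)] = [0,y^2]$, we have $\cQ^{\otimes 2} \simeq \Lpsi(y)$, and $\cQ^{\otimes 4}$ is trivial. The second summand is thus $\cQ^{-1}$. \qed

\subsection*{The monodromy groups.}

\begin{lem}\label{lemValue}
The trace of $\Frob_q$ on the stalk of $\cK_q$ at $0$ is $-q_0^2(1+i)$.
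\end{lem}

\begin{proof}
Let $Q$ be the trace function of $\cQ$ on $\F_q$. As $m$ divides $q^2+1$, it is prime to $q-1$, so the trace is $-\sum_{y \in \F_q} Q(y)$.

If $\Tr(y) = 0$, write $y = h^2+h$ with $h \in \F_q$. By lemma \ref{lemWitt}, $Q(y) = \psi(h^{1+q_0} + h^{1+2q_0})$. This equals $1$, because $(h^{1+2q_0})^{q_0} = h^{1+q_0}$. The remaining elements of $\F_q$ are the $y+1$ with $\Tr(y) = 0$. We have
\begin{equation*}
[y+1, b(y+1)] = [y,b(y)] + [1,b(1)] + \Big[0, \ y + \sum_{j=1}^n (y + y^{2^j})\Big],
\end{equation*}
and the last vector has trace zero. Hence $Q(y+1) = Q(1) = ((-1)^ni)^{2n+1} = i$. The sum is therefore $\frac{q}{2}(1+i)$.
\end{proof}

\begin{thm}\label{thmSuzuki}
The geometric monodromy group of $\cK_q$ is $\Sz(q)$, acting through $\rho$ or $\bar{\rho}$. For $\gamma = (-i)^n(i-1)$, the arithmetic monodromy group of $\cK_q \otimes \gamma^{-\deg}$ is $\Aut(\Sz(q))$ over $\F_2$ and $\Sz(q)$ over $\F_q$.
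\end{thm}

\begin{proof}
Let $\Gamma \subset \Sz(q)$ be the image of $\pi_1(\A^1_{\F})$ under \eqref{eqMonodromy}. By theorem \ref{thmComparison}, the restriction of $\rho \oplus \bar{\rho}$ to $\Gamma$ has length two. So $\rho$ stays irreducible on $\Gamma$, and $|\Gamma| \geq D^2 = q(q-1)^2/2$. This exceeds both $4(q+\theta+1)$ and $q^{5/3}$, which excludes the last two cases of (S3). The group $\Gamma$ has no nontrivial quotient of odd order, since $\A^1_{\F}$ has no nontrivial connected tame covering. If $\Gamma$ were contained in a Borel subgroup it would thus be a $2$-group. This is impossible, because $D$ is not a power of $2$. Hence $\Gamma = \Sz(q)$, which proves the first claim.

It follows that \eqref{eqMonodromy} is surjective. So $\cK_q$ corresponds to a summand of $H^1(C)$, say $\rho$, which is stable under $\Sz(q) \rtimes \Gal(\F/\F_2)$. The element $\Frob_q$ is central in this group and acts on $\rho$ by a scalar $\mu = q_0(-1 \pm i)$. By lemma \ref{lemValue}, there is $s \in \Sz(q)$ with $\mu \, \Tr(\rho(s)) = -q_0^2(1+i)$. If $\mu = q_0(-1-i)$ we would get $\Tr(\rho(s)) = q_0$, contradicting (S2). So $\mu = q_0(i-1)$.

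From $(i-1)^2 = -2i$ we get $\gamma^{2n+1} = q_0(i-1)(-i)^{2n(n+1)} = \mu$. Therefore $\cK_q \otimes \gamma^{-\deg}$ is a representation of $\Sz(q) \rtimes \Gal(\F_q/\F_2) = \Aut(\Sz(q))$. It is faithful, because every nontrivial normal subgroup of this group contains $\Sz(q)$. Both remaining claims follow.
\end{proof}

\section{The Ree groups}\label{secRee}

In this section $p = 3$, $q_0 = 3^n$ with $n \geq 1$, and
\begin{equation*}
q = 3q_0^2, \qquad \theta = 3q_0, \qquad m = q - \theta + 1, \qquad d = q^2 - q + 1 = m(q+\theta+1).
\end{equation*}
The integer $m$ is odd and divides $q^3+1$, so it is prime to $q(q-1)$. Let $f$ be the polynomial \eqref{eqf} and $\phi(x) = f(x^m)$, which is monic of degree $d$. Let $\cL$ be the sheaf $\Lchi(x) \otimes \Lpsi(\phi(x))$ on $\Gm$, extended by zero, and define $\cK'_q[1] = \FT_{\psi}(\cL[1])$. By (F1)--(F3), the sheaf $\cK'_q$ is lisse on $\A^1$ and geometrically irreducible of rank $d$. Its monodromy at infinity is the sum of a tame character and of $\Phi_{\psi}(\cL_{\infty})$, which has rank $d-1$.

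\subsection*{Recollection on the Ree curve.}

Let $\Gamma = \Ree(q)$ and let $C$ be its compactified Deligne-Lusztig curve over $\F$. The first two facts below are in \cite{Pedersen}, \cite{HP} and \cite{Gross}, and the third is in \cite{Ree} and \cite{Ward}.
\begin{enumerate}
\item[(R1)] The function field of $C$ is generated by $w,w_1,w_2$, with
\begin{equation*}
w_1^q - w_1 = w^{q_0}u, \qquad w_2^q - w_2 = w^{2q_0}u, \qquad \text{where } u = w^q - w.
\end{equation*}
The function $w$ has a single pole. Its stabilizer is a Borel subgroup $B$ of $\Gamma$, and consists of the automorphisms
\begin{gather*}
w \mapsto aw + b, \qquad w_1 \mapsto a^{q_0+1}w_1 + ab^{q_0}w + c, \\
w_2 \mapsto a^{2q_0+1}w_2 + 2a^{q_0+1}b^{q_0}w_1 + ab^{2q_0}w + e,
\end{gather*}
with $a \in \F_q^{\times}$ and $b,c,e \in \F_q$.
\item[(R2)] The quotient $C/\Gamma$ is a projective line, and $C \rightarrow C/\Gamma$ is branched over exactly two points. One is the image of the pole of $w$. At the other, the inertia group is cyclic of order $m$.
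\item[(R3)] The group $\Gamma$ is simple, and its outer automorphism group is cyclic of order $2n+1$. It has a unique irreducible representation $\rho$ of degree $d$. The character values of $\rho$ lie in $\{d, 1-q, 0, \pm 1, 3\}$.
\end{enumerate}
Let $U \subset B$ be the Sylow $3$-subgroup $\{a = 1\}$, which is the derived subgroup of $B$. Let $U' = \{a = 1, b = 0\}$ be the Galois group of $C$ over the $w$-line. We denote by $\lambda$ the character of $U'$ defined by the sheaf $\Lpsi(w^{2q_0}u)$.

\begin{lem}\label{lemBorel}
The representation $\Sigma = \mathrm{Ind}_{U'}^B \lambda$ is irreducible of degree $d-1$. The restriction of $\rho$ to $B$ is the sum of $\Sigma$ and of a character trivial on $U$.
\end{lem}

\begin{proof}
The characters of $U'$ are given by the sheaves $\Lpsi((\alpha w^{2q_0} + \beta w^{q_0})u)$, for $(\alpha,\beta) \in \F_q^2$. The substitution $w \mapsto aw+b$ takes $(1,0)$ to $(a^{2q_0+1}, 2a^{q_0+1}b^{q_0})$. The exponent $2q_0+1$ is prime to $q-1$, since $3(2q_0+1)(2q_0-1) = 4q-3$. So $B/U'$ acts simply transitively on the characters with $\alpha \neq 0$, and $\Sigma$ is irreducible of degree $q(q-1)$. These are the characters which are nontrivial on the translations of $w_2$. As $\rho$ is faithful, one of them occurs in $\rho$, hence so does $\Sigma$. A complement has dimension one.
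\end{proof}

Choose the coordinate $Z$ on $C/\Gamma$ with its pole at the first branch point and its zero at the second. The completed local field at the pole is $\F((1/Z)) = \F((u^{1-q}))$. We scale $Z$ so that
\begin{equation}\label{eqZ}
u^{q-1} = Z\,(1 + O(1/Z)).
\end{equation}
We pull the covering back along $Z = (-t)^m$ and normalize. By Abhyankar's lemma we get a $\Gamma$-torsor on the $t$-line $\A^1_{\F}$, which is connected because $\Gamma$ has no nontrivial cyclic quotient. Its inertia group at infinity is still $B$, because $m$ is prime to $|B|$. Let $\cG$ be the local system attached to this torsor and to $\rho$.

\begin{thm}\label{thmRee}
We have $\cK'_q \simeq \cG$ on $\A^1_{\F}$, so the geometric monodromy group of $\cK'_q$ is $\Gamma$ acting through $\rho$. The arithmetic monodromy group of $\cK'_q \otimes \gs^{-\deg}$ is $\Aut(\Gamma)$ over $\F_3$ and $\Gamma$ over $\F_q$.
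\end{thm}

We compare the two sheaves at a critical point $\xi$ of the phase $\phi(x) + tx$. Let $E = \F((1/\xi))$ and $y = \xi^m$. We view $E$ as an extension of $E_0 = \F((1/t))$ through $t = -\phi'(\xi)$. As $m \equiv 1 \pmod 3$, we have $\xi\phi'(\xi) = yf'(y)$, which gives
\begin{equation}\label{eqt}
-t = \xi^{q(q-1)}(1+\eta), \qquad \eta = y^{1-q} - y^{-q-q_0} - y^{-q-\theta},
\end{equation}
and
\begin{equation}\label{eqCritical}
\phi(\xi) + t\xi = f(y) - yf'(y) = y^{\theta+2}.
\end{equation}
Since $\phi'' \neq 0$, the extension $E/E_0$ is separable, of degree $q(q-1)$. We denote the absolute Galois groups by $I_E \subset I_{E_0}$. The theorem rests on three lemmas.

\begin{lem}\label{lemPhase}
The restriction of $(\cK'_q)_{\infty}$ to $I_E$ contains the character $\Lpsi(y^{\theta+2})$.
\end{lem}

\begin{lem}\label{lemMatch}
The subgroup $I_E$ is the inverse image of $U'$ under $I_{E_0} \rightarrow B$, and $\lambda$ pulls back to $\Lpsi(y^{\theta+2})$.
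\end{lem}

\begin{lem}\label{lemDet}
The determinant of $\Frob_3$ on the stalk of $\cK'_q$ at $0$ is $\omega\gs^d$, with $\omega^3 = 1$.
\end{lem}

\begin{proof}[Proof of theorem \ref{thmRee}]
By lemmas \ref{lemPhase} and \ref{lemMatch} and Frobenius reciprocity, $(\cK'_q)_{\infty}$ contains the irreducible representation $\Sigma$ of degree $d-1$. Hence $\Phi_{\psi}(\cL_{\infty}) \simeq \Sigma$, and all slopes of $\Sigma$ are $>1$. By lemma \ref{lemBorel}, $\cG_{\infty}$ is the sum of $\Sigma$ and of a tame character.

Write $\FT_{\psi^{-1}}(\cG[1]) = \cM[1]$. By (F3) the sheaf $\cM$ is lisse on $\Gm$ and tame at $0$. By (F1) and (F2) we have $\cM_{\infty} \simeq \Phi_{\psi^{-1}}(\Sigma) \simeq \cL_{\infty}$. So $\cM \otimes \cL^{-1}$ has rank one on $\Gm$, is unramified at infinity and is tame at $0$. It is therefore trivial. As $\cM$ and $\cL$ are middle extensions, they are isomorphic, and Fourier inversion gives $\cK'_q \simeq \cG$.

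The image of $\pi_1(\A^1_{\F_3})$ normalizes $\Gamma$, which defines a homomorphism $\alpha : \pi_1(\A^1_{\F_3}) \rightarrow \Aut(\Gamma)$. A Frobenius element of the decomposition group at infinity normalizes $B$. It acts on the tame quotient $B/U \simeq \Z/(q-1)$ by multiplication by $3^{\pm 1}$, an automorphism of order $2n+1$. An element of $\Gamma$ normalizing $B$ lies in $B$ and acts trivially on $B/U$. By (R3) it follows that $\alpha$ is surjective, and that it maps $\pi_1(\A^1_{\F_q})$ onto $\Gamma$.

The representation $\rho$ has $2n+1$ extensions to $\Aut(\Gamma)$. They form a torsor under a group of characters of odd order, on which complex conjugation acts by inversion. So exactly one of them, say $\tilde{\rho}$, has a real character. By uniqueness this character is rational. The representation $\tilde{\rho}$ is faithful, and its determinant is trivial, being real and of odd order. By Schur's lemma there is a scalar $\varepsilon$ such that
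\begin{equation*}
\cK'_q \otimes \gs^{-\deg} \simeq (\tilde{\rho} \circ \alpha) \otimes \varepsilon^{\deg}.
\end{equation*}
We have $\phi(x) = x$ for $x \in \F_3$, so the left hand side has trace $-1$ at the point $0$ of $\F_3$. Hence $\varepsilon$ is rational. Lemma \ref{lemDet} gives $\varepsilon^{3d} = 1$, and $3d$ is odd, so $\varepsilon = 1$.
\end{proof}

\subsection*{Proof of lemma \ref{lemPhase}}

The representation in question is the $H^1_c$ of $\Lchi(x) \otimes \Lpsi(\phi(x) + tx)$ on $\Gm$ over a separable closure of $E$. Put $x = \xi(1+\epsilon)$ and write $f = \sum c_jy^j$. By \eqref{eqCritical},
\begin{equation*}
\phi(x) + tx = y^{\theta+2} + S, \qquad S = \sum_j c_jy^j\big((1+\epsilon)^{jm} - 1 - jm\epsilon\big).
\end{equation*}
Let $\mathcal{O}$ be the ring of integers of $E(\sqrt{\xi})$ and put $\epsilon = y^{-(\theta+2)/2}v$. We claim that $S$ lies in $\mathcal{O}[v]$ and reduces to $-v^2$. We check this term by term.
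\begin{enumerate}
\item For $j = q+\theta+1$ we have $jm = d \equiv 1 \pmod q$, so the bracket is divisible by $\epsilon^q$. The term reduces to zero because $q+\theta+1 < q(\theta+2)/2$.
\item For $j = \theta+2$ we have $jm \equiv 2 \pmod 3$, so the bracket is $\epsilon^2 + O(\epsilon^3)$. The term reduces to $-v^2$.
\item For $j = 2q_0+1$ and $j = 1$ the bracket is divisible by $\epsilon^2$ and $j < \theta+2$. These terms reduce to zero.
\end{enumerate}
Let $\mathcal{U}$ be the open subscheme $1+\epsilon \neq 0$ of $\mathrm{Spec}\,\mathcal{O}[v]$. It is smooth over $\mathcal{O}$, with generic fiber $\Gm$ and special fiber $\A^1_{\F}$. The sheaf $\mathcal{N} = \Lchi(1+\epsilon) \otimes \Lpsi(S)$ is lisse on $\mathcal{U}$, so its nearby cycles are $\Lpsi(-v^2)$. By \cite[XIII, 2.1.7]{SGA7} we get maps
\begin{equation*}
H^1_c(\A^1_{\F}, \Lpsi(-v^2)) \rightarrow H^1_c(\Gm, \mathcal{N}) \rightarrow H^1(\Gm, \mathcal{N}) \rightarrow H^1(\A^1_{\F}, \Lpsi(-v^2)),
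\end{equation*}
whose composite forgets supports. This composite is an isomorphism of lines, so the first map is injective.

The functions $S$ and $\epsilon$ are defined over $E$, so the first map is $I_E$-equivariant by transport of structure. As $m(\theta+2)$ is odd, an element of $I_E$ acts on the special fiber by $v \mapsto -v$ if it changes the sign of $\sqrt{\xi}$, and trivially otherwise. This involution acts by $-1$ on $H^1_c(\A^1_{\F}, \Lpsi(-v^2))$, since its invariants are $H^1_c(\A^1_{\F}, \Lpsi(-v)) = 0$. Thus $H^1_c(\Gm, \mathcal{N})$ contains the character $\Lchi(\xi)$. The original sheaf is $\mathcal{N} \otimes \Lchi(\xi) \otimes \Lpsi(y^{\theta+2})$, and the two quadratic characters cancel. \qed

\subsection*{Proof of lemma \ref{lemMatch}}

We first embed $\F((1/w))$ into $E$ over $\F((1/Z))$. By \eqref{eqt} we have $Z = y^{q(q-1)}(1+\eta)^m$ in $E$. By Hensel's lemma, \eqref{eqZ} has a solution
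\begin{equation*}
u = y^q\big(1 - \eta + O(\eta^2)\big) = y^q - y + y^{-q_0} + y^{-\theta} + O(y^{2-q}).
\end{equation*}
The equation $w^q - w = u$ then has a solution $w = y + \delta$ in $E$, with
\begin{equation*}
\delta = -y^{-q_0} - y^{-\theta} + O(y^{2-q}).
\end{equation*}
This gives the embedding. The degree of $\F((1/w))$ over $\F((1/Z))$ is $q(q-1)$, which is prime to $m$. So $E$ is the compositum of $\F((1/w))$ and $E_0$, which proves the first claim.

Next, $w^{2q_0}u = (w^{\theta+2})^{q_0} - w^{2q_0+1} \sim w^{\theta+2} - w^{2q_0+1}$. We compute modulo the maximal ideal of $E$, all of whose elements are $\sim 0$. Since $q_0 \geq 3$, we have $\theta + 3 < q$ and $q_0 + 1 < q_0^2$, and therefore
\begin{align*}
w^{\theta+2} &\equiv y^{\theta+2} + 2y^{\theta+1}\delta + y^{\theta}\delta^2 \equiv y^{\theta+2} + y^{2q_0+1} + y + y^{q_0}, \\
w^{2q_0+1} &\equiv y^{2q_0+1} + y^{2q_0}\delta \equiv y^{2q_0+1} - y^{q_0}.
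\end{align*}
The difference is $y^{\theta+2} + y + 2y^{q_0} \sim y^{\theta+2} + 3y = y^{\theta+2}$. \qed

\subsection*{Proof of lemma \ref{lemDet}}

The $L$-function of $\cL$ is $\det(1 - T\,\Frob_3)$ on the stalk in question. Comparing the coefficients of $T^d$ gives
\begin{equation*}
\det(-\Frob_3) = \sum_{e_1, \dots, e_{d-1} \in \F_3} \ \sum_{e_d \in \F_3^{\times}} \chi(e_d)\,\psi(\Theta),
\end{equation*}
where $\Theta$ is $\phi(x_1) + \dots + \phi(x_d)$ written in the elementary symmetric functions $e_j$. If $e_j$ has weight $j$, then all terms of $\Theta$ have weight at most $d$. Put $d' = (d-1)/2$. As $d \equiv 1 \pmod 6$, Newton's formulas give
\begin{equation*}
\Theta = e_d + \sum_{j=1}^{d'} e_{d-j}\big(-e_j + R_j(e_1, \dots, e_{j-1})\big) + R(e_1, \dots, e_{d'})
\end{equation*}
for some polynomials $R_j$ and $R$. The sum over $e_d$ is $\gs$. The sums over the $e_{d-j}$ contribute $3^{d'}$ and leave a single value of $(e_1, \dots, e_{d'})$. Hence $\det(\Frob_3) = -3^{d'}\gs\,\omega$ with $\omega^3 = 1$. Since $\gs^2 = -3$ and $d' = q(q-1)/2$ is odd, this equals $\omega\gs^d$. \qed

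\subsection*{Values over $\F_q$.}

We end with a consequence that can be tested directly.

\begin{corol}
For every $a \in \F_q$ we have
\begin{equation*}
-\gs^{-(2n+1)}\sum_{y \in \F_q^{\times}} \chi(y)\,\psi(ay^{3q_0+2} - y) \in \{0, \pm 1, 3\}.
\end{equation*}
\end{corol}

\begin{proof}
On $\F_q$ the map $x \mapsto y = x^m$ is bijective, with inverse $x = y^{\theta+2}$, and $\psi(f(y)) = \psi(-y^{\theta+2} - y)$. So the number above is the trace of $\cK'_q \otimes \gs^{-\deg}$ at $t = a+1$. By theorem \ref{thmRee} it is a character value of $\rho$. Its absolute value is less than $\sqrt{q}$, which excludes $d$ and $1-q$ in (R3).
\end{proof}

For $q = 27$ and $a = 0, -1, 1$, a direct computation gives the values $1, -1, 3$.

\end{document}
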